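# Almost sure scattering for the energy-critical NLS on $\mathbb R^4$ without symmetry, via an optimal-transport Morawetz inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure global existence and scattering for the defocusing cubic NLS on $\mathbb R^4$, under the standard unit-scale Wiener randomization, for every $f\in H^s$ with $s>15/19$. No symmetry or smallness is assumed. For radial $f$ we lower the best known threshold from $s>1/2$ to $s>\sqrt3/4$. Both results rest on a new Morawetz inequality whose weight solves a Monge–Ampère equation determined by the mass density.

## 1. Introduction

Consider
$$(i\partial_t+\Delta)u=\mathcal N(u):=|u|^2u\qquad\text{on }\mathbb R\times\mathbb R^4.\tag{1.1}$$
Fix $\varphi\in C_c^\infty(\mathbb R^4)$ with $\sum_{k\in\mathbb Z^4}\varphi(\xi-k)=1$, and let $\square_k=\varphi(-i\nabla-k)$. Let $X_k$ be independent, mean-zero, real or complex Gaussians with uniformly bounded variances. The Wiener randomization of $f$ is
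$$f^\omega=\sum_kX_k\,\square_kf.\tag{1.2}$$

### Known results

Finite-energy solutions of (1.1) are global and scatter, by Ryckman–Visan [10]. For the data (1.2), Killip–Murphy–Visan [6] proved almost sure scattering when $f\in H^s$ is radial and $s>5/6$. Dodson–Lührmann–Mendelson [3] improved this to radial $f$ and $s>1/2$. For general $f$ and $s>1/3$, they proved local well-posedness, and scattering conditional on an a priori energy bound.

The radial assumption has so far been removed only by changing the randomization. Spitz [13] treats $s>5/7$ after also randomizing in physical space and in the angular variable. Shen–Soffer–Wu [12] treat every $s$ after replacing the unit cubes at frequency $N$ by cubes of side $N^{-a}$, with $a>10$. Both proofs use a gain of derivatives for the free evolution that comes from the modified randomization, and neither covers (1.2).

To my knowledge, [3] is the best result for (1.2), and almost sure scattering for general $f\in H^s$ was not known for any $s<1$.

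### New results

**Theorem 1.** *Let $f\in H^s(\mathbb R^4)$ with $s<1$. Assume either*

*(a) $s>\frac{15}{19}\approx0.789$, with no symmetry assumption; or*

*(b) $f$ is radial and $s>\frac{\sqrt3}{4}\approx0.433$.*

*Then, almost surely, (1.1) has a global solution $u=e^{it\Delta}f^\omega+v$ with $v(0)=0$ and $v\in C(\mathbb R;H^1)\cap L^4_tL^8_x$. It is unique in this class, and there are $u_\pm\in H^1$ such that*
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}(f^\omega+u_\pm)\|_{H^1}=0.$$

Part (a) removes the symmetry assumption from the theorem of [6] and also lowers its regularity. Part (b) improves on [3]. I do not claim that either threshold is optimal.

**Notation.** The letters $M,N$ denote dyadic integers. The operator $P_{\le N}$ has a smooth radial symbol $\chi(\xi/N)$, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. Set $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$ for $N\geq2$. Write $w_N=P_Nw$, $w_{\le N}=P_{\le N}w$, $w_{<N}=w_{\le N}-w_N$, and $D_yw=w(\cdot-y)-w$. We abbreviate $L^q_tL^r_x$ to $L^qL^r$, and $\|\cdot\|_r$ is a spatial norm. Define
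$$\|w\|_B=\sum_NN^{1/2}\|w_N\|_2,\qquad \mathcal Z(w)=\|w\|_{L^{9/2}_{t,x}}^{9/2}+\|w\|_{L^{5/2}L^5}^{5/2}.$$

The main tool is the following deterministic estimate.

**Theorem 2.** *Let $I$ be a compact interval and let $w\in C^1(I;H^\infty(\mathbb R^4))$ solve $(i\partial_t+\Delta)w=|w|^2w+e$. For every $M$, with an absolute constant,*
$$\mathcal Z(w_{\le M})\lesssim\big(\|w\|_{L^\infty L^2}^2+\|ew\|_{L^1_{t,x}}\big)^{1/4}\big(\|w\|_{L^\infty B}^2+\|e\nabla w\|_{L^1_{t,x}}+M\|ew\|_{L^1_{t,x}}\big).$$
*In particular, if $e=0$, then $\mathcal Z(w)\lesssim\|w\|_{L^\infty L^2}^{1/2}\|w\|_{L^\infty B}^2$.*

This estimate is translation invariant, has polynomial constants, and controls a higher power of $|w|$ than the energy does. It is a Schrödinger analogue of Serre's bound on $\iint\rho^{1/d}p$ for compressible Euler flows [11]. Serre's theorem requires a positive stress tensor, and the Schrödinger stress tensor is not positive. The key point is that its indefinite part has a good sign when tested against the optimal transport potential of the density.

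Hölder's inequality gives $\|w\|_{14/3}^{7/2}\le\|w\|_5^{5/4}\|w\|_{9/2}^{9/4}$, and hence
$$\iint|h|^{1/2}|w|^{7/2}\,dx\,dt\le\|h\|_{L^\infty L^2}^{1/2}\,\mathcal Z(w).\tag{1.3}$$
We also use the Strichartz estimates [5] and the standard local smoothing estimate (see [6, §2.1]):
$$\|\langle x\rangle^{-a}e^{it\Delta}h\|_{L^2_{t,x}}\lesssim_a\|h\|_{\dot H^{-1/2}},\qquad a>\tfrac12.\tag{1.4}$$

## 2. The Morawetz inequality

### 2.1. The weight

We first work on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^4$, $L\ge1$, and later let $L\to\infty$. We use the classical solvability of the periodic Monge–Ampère equation [8, 2]:

*If $g>0$ is smooth on $\mathbb T$ and $\int g=1$, there is a unique smooth mean-zero $\psi$ on $\mathbb T$ such that*
$$H:=L^{-1}\mathrm{Id}+\nabla^2\psi>0,\qquad\det H=g.$$

Call $\psi$ the *potential* of $g$. It has the following properties.

- On each circle in the $x_k$ direction, $\partial_k\psi$ vanishes somewhere and has derivative greater than $-1/L$. Hence $|\partial_k\psi|\le1$ and $|\nabla\psi|\le2$.
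- The cofactor matrix $gH^{-1}$ is divergence free.
- The linearized operator $\operatorname{div}(gH^{-1}\nabla\,\cdot)$ is an isomorphism between Hölder spaces of mean-zero functions. By the implicit function theorem, $g\in C^1(I;C^\infty)$ implies $\psi\in C^1(I;C^\infty)$.

We need Serre's inequality [11] in the following form. For a smooth positive definite symmetric matrix field $A$,
$$\Big(\int_{\mathbb T}(\det A)^{1/3}\Big)^{3/4}\lesssim\int_{\mathbb T}\big(|\operatorname{div}A|+L^{-1}\operatorname{tr}A\big).\tag{2.1}$$
To prove it, put $\mu=\int(\det A)^{1/3}$ and take the potential of $(\det A)^{1/3}/\mu$. The arithmetic–geometric mean inequality gives $A:H\ge4\mu^{-1/4}(\det A)^{1/3}$. Now integrate, and integrate by parts in $A:\nabla^2\psi$.

**Lemma 3.** *Let $\rho>0$ be smooth on $\mathbb T$, let $m=\int\rho$, and let $\psi$ be the potential of $\rho/m$. Then*
$$Q:=-\int\rho\,H:\nabla^2\log\rho\ \ge0,\qquad m^{-1/4}\|\rho\|_{5/2}^{5/4}\lesssim Q+L^{-2}\big(m+\|\nabla\rho\|_1\big).$$

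*Proof.* Write $H^{ij}$ for the entries of $H^{-1}$ and sum over repeated indices. We differentiate the Monge–Ampère equation twice, as is done for Sobolev estimates of transport maps in [7]:
$$\partial_k\log\rho=H^{ij}\psi_{ijk},\qquad\partial_{kl}\log\rho=H^{ij}\psi_{ijkl}-H^{ia}H^{jb}\psi_{abl}\psi_{ijk}.$$
Since $\rho H^{-1}$ is divergence free, one integration by parts gives $Q=\int\rho q$, where
$$q=H^{ij}\psi_{ikl}\psi_{jkl}+H_{kl}H^{ia}H^{jb}\psi_{abl}\psi_{ijk}.$$
At a given point, choose orthonormal coordinates in which $H=\operatorname{diag}(\lambda_i)$. Then
$$q=\sum_{i,j,k}\psi_{ijk}^2\Big(\frac1{\lambda_i}+\frac{\lambda_k}{\lambda_i\lambda_j}\Big)\ge0.$$
At the same point, $\partial_k(H^{1/2})_{ij}=\psi_{ijk}/(\sqrt{\lambda_i}+\sqrt{\lambda_j})$. Therefore
$$|\operatorname{div}H^{1/2}|^2\le4q,\qquad|H^{1/2}\nabla\log\rho|^2=\sum_k\lambda_k\Big(\sum_i\frac{\psi_{iik}}{\lambda_i}\Big)^2\le4q.$$

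Apply (2.1) to $A=\rho^{7/4}H^{1/2}$. We have
$$(\det A)^{1/3}=m^{-1/6}\rho^{5/2},\qquad|\operatorname{div}A|\lesssim\rho^{7/4}q^{1/2},\qquad\operatorname{tr}A\lesssim\rho^{7/4}(\operatorname{tr}H)^{1/2}.$$
By Cauchy–Schwarz,
$$m^{-1/8}\Big(\int\rho^{5/2}\Big)^{3/4}\lesssim\Big(\int\rho^{5/2}\Big)^{1/2}\Big(Q+L^{-2}\int\rho\operatorname{tr}H\Big)^{1/2}.$$
Finally, $\int\rho\operatorname{tr}H=4m/L-\int\nabla\rho\cdot\nabla\psi\lesssim m+\|\nabla\rho\|_1$. ∎

### 2.2. Monotonicity

**Lemma 4.** *Let $\rho,j\in C^1(I;C^\infty(\mathbb T))$ and $\Theta,p,R\in C(I;C^\infty(\mathbb T))$, with $\rho>0$, $p\ge0$ and $\Theta$ a symmetric matrix. Suppose that*
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj+\operatorname{div}(\Theta-\nabla^2\rho+p\,\mathrm{Id})=R,\tag{2.2}$$
$$\rho\,\Theta\ge j\otimes j+\nabla\rho\otimes\nabla\rho.\tag{2.3}$$
*Let $m,\psi(t),Q(t)$ be as in Lemma 3. Then*
$$\frac d{dt}\int j\cdot\nabla\psi\ge Q+4m^{-1/4}\int p\rho^{1/4}-2\|R\|_1-\frac1L\int(\operatorname{tr}\Theta+4p).$$

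*Proof.* The mass $m$ is constant. Put $\Gamma=\rho H^{-1}$. Differentiating $m\det H=\rho$ in time gives $\partial_t\rho=\operatorname{div}(\Gamma\nabla\psi_t)$. Hence
$$\int j\cdot\nabla\psi_t=\int\psi_t\,\partial_t\rho=-\int\Gamma\nabla\psi_t\cdot\nabla\psi_t=:-d.$$
Cauchy–Schwarz gives $d\le d^{1/2}(\int\Gamma^{-1}j\cdot j)^{1/2}$, so
$$\int j\cdot\nabla\psi_t\ge-\int\frac{Hj\cdot j}{\rho}.\tag{2.4}$$

By the momentum equation,
$$\int\partial_tj\cdot\nabla\psi=\int H:(\Theta-\nabla^2\rho)+\int p\operatorname{tr}H+\int R\cdot\nabla\psi-\frac1L\int(\operatorname{tr}\Theta+4p).$$
By (2.3),
$$H:(\Theta-\nabla^2\rho)\ge\frac{Hj\cdot j}\rho-\rho\,H:\nabla^2\log\rho.$$
Also $\operatorname{tr}H\ge4(\rho/m)^{1/4}$. Adding (2.4) proves the lemma. ∎

### 2.3. Proof of Theorem 2

For a function $z$, let
$$\rho[z]=|z|^2,\qquad j[z]=2\operatorname{Im}(\bar z\nabla z),\qquad\Theta[z]=4\operatorname{Re}(\nabla\bar z\otimes\nabla z).$$
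These satisfy (2.3) with equality. By Cauchy–Schwarz, (2.3) is preserved under sums and integrals with nonnegative weights.

The equation for $w$ gives
$$\partial_t\rho[w]+\operatorname{div}j[w]=S:=2\operatorname{Im}(\bar we),$$
$$\partial_tj[w]+\operatorname{div}\big(\Theta[w]-\nabla^2\rho[w]+|w|^4\mathrm{Id}\big)=R_0:=4\operatorname{Re}(\bar e\nabla w)-2\nabla\operatorname{Re}(\bar we).$$

**Step 1: removing the mass source.** We add free waves that carry away the mass lost by $w$ and supply the mass it gains. Let $\zeta_0=cM^2\langle Mx\rangle^{-5}$, with $c>0$ chosen so that $\|\zeta_0\|_2=1$. Put $\zeta(t)=e^{it\Delta}\zeta_0$ and $\eta=\zeta_0^2$. Write $I=[t_0,t_1]$, and let $S_\pm$ be the positive and negative parts of $S$. For each $\alpha\in\{\rho,j,\Theta\}$ define
$$\alpha^*(t)=\eta*\alpha[w(t)]+\int_{t_0}^tS_-(t')*\alpha[\zeta(t-t')]\,dt'+\int_t^{t_1}S_+(t')*\alpha[\zeta(t-t')]\,dt'.$$
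Also put $p^*=\eta*|w|^4$ and $R^*=\eta*R_0$.

The functions $\alpha^*$ lie in $C^1(I;W^{k,1}(\mathbb R^4))$ for every $k$, and they satisfy (2.3). Since $\rho[\zeta_0]=\eta$ and $j[\zeta_0]=0$, the starred quantities satisfy (2.2) exactly. Moreover,
$$m^*:=\int\rho^*\le\|w\|_{L^\infty L^2}^2+2\|ew\|_{L^1_{t,x}},\qquad\|R^*\|_{L^1_{t,x}}\lesssim\|e\nabla w\|_{L^1_{t,x}}+M\|ew\|_{L^1_{t,x}}.\tag{2.5}$$
The kernel of $P_{\le M}$ is $O(\eta)$, so Jensen's inequality gives
$$|w_{\le M}|^2\lesssim\rho^*,\qquad|w_{\le M}|^4\lesssim p^*.\tag{2.6}$$

**Step 2: periodization.** Sum each starred quantity over its $L\mathbb Z^4$-translates, and add the constant $L^{-5}$ to the density. The resulting $\rho,j,\Theta,p,R$ satisfy the hypotheses of Lemma 4, with $m=m^*+L^{-1}$. On $[-L/2,L/2]^4$ we have $\rho\ge\rho^*$ and $p\ge p^*$.

**Step 3: the boundary terms.** Since $\|j[\zeta(t)]\|_1\lesssim M$,
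$$\int_{\mathbb T}j\cdot\nabla\psi=\int_{\mathbb R^4}j[w]\cdot(\eta*\nabla\psi)+O\big(M\|ew\|_{L^1_{t,x}}\big).$$
Fix $k$ and put $a=\eta*\partial_k\psi$. Then $|a|\le1$ and $\partial_ka\ge-1$, so
$$\int|\partial_ka|\,|w_N|^2\le\int(\partial_ka+2)|w_N|^2\lesssim N\|w_N\|_2^2.$$
It follows that
$$\Big|\int a\,\overline{w_{N_1}}\,\partial_kw_{N_2}\Big|\lesssim(N_1N_2)^{1/2}\|w_{N_1}\|_2\|w_{N_2}\|_2.$$
This is immediate for $N_2\le N_1$. For $N_2>N_1$, integrate by parts and apply Cauchy–Schwarz with the weight $|\partial_ka|$. Summing in $N_1,N_2$ gives
$$\Big|\int_{\mathbb T}j\cdot\nabla\psi\Big|\lesssim\|w\|_{L^\infty B}^2+M\|ew\|_{L^1_{t,x}}.\tag{2.7}$$

**Step 4: conclusion.** Integrate Lemma 4 over $I$, and use Lemma 3 and (2.5)–(2.7). The terms carrying $L^{-1}$ or $L^{-2}$ tend to zero as $L\to\infty$, because $\Theta^*$, $p^*$ and $\nabla\rho^*$ are integrable on $I\times\mathbb R^4$. This proves the stated estimate. When $e=0$, let $M\to\infty$. ∎

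## 3. Reduction of Theorem 1 to an energy bound

Write $F=e^{it\Delta}f^\omega$ and
$$\Sigma_N=\Big(\sum_k|\nabla e^{it\Delta}\square_kf_N|^2\Big)^{1/2}.$$

**Lemma 5.** *Let $f\in H^s$ and $0<\sigma<s$. Almost surely, with constants depending on $\omega$ but not on $N$,*
$$\|F_N\|_{L^\infty L^2}+\|F_N\|_{L^2L^\infty}+\|F_N\|_{L^4L^\infty}+\|F_N(0)\|_4\lesssim N^{-\sigma},\tag{3.1}$$
$$|\nabla F_N|\le N^{s-\sigma}\Sigma_N+E_N,\quad\text{where }\ \|E_N\|_{L^2L^4}\lesssim N^{-10}.\tag{3.2}$$
*If $f$ is radial, then also*
$$\|\langle x\rangle^{3/4}F_N\|_{L^2L^\infty}\lesssim N^{-1/2-\sigma}\qquad(N\ge2).\tag{3.3}$$

The bounds (3.1) and (3.3) are essentially in [6, 3]. We include the proofs.

*Proof.* It suffices to bound the expectation of each norm with an additional negative power of $N$, and then sum over $N$. We use the Gaussian bound $\|\sum X_kc_k\|_{L^r_\omega}\lesssim_r\|c\|_{\ell^2}$.

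Let $q\in\{2,4\}$ and $4\le r<\infty$. Minkowski's inequality, Bernstein's inequality on unit cubes, and the Strichartz estimates give
$$\mathbb E\|F_N\|_{L^qL^r}\lesssim\Big(\sum_k\|e^{it\Delta}\square_kf_N\|_{L^qL^r}^2\Big)^{1/2}\lesssim N^{-s}.$$
Passing from $L^r_x$ to $L^\infty_x$ costs $N^{4/r}$, and we take $r$ large. The same argument at $t=0$ bounds $\|F_N(0)\|_4$ and the conserved norm $\|F_N\|_2$. This proves (3.1).

Let $E_N=|\nabla F_N|\mathbf 1_{\{|\nabla F_N|>N^{s-\sigma}\Sigma_N\}}$. For every $r>0$ we have, pointwise, $\mathbb E\,E_N^4\lesssim_rN^{-r(s-\sigma)}\Sigma_N^4$. The endpoint Strichartz estimate gives $\|\Sigma_N\|_{L^2L^4}\lesssim N$. Taking $r$ large proves (3.2).

For (3.3), note that the numbers $\square_kh(x)$ are, up to a constant, the Fourier coefficients of the periodization of $y\mapsto\check\varphi(y)h(x-y)$. Parseval and Cauchy–Schwarz give
$$\sum_k|\square_kh|^2\lesssim\langle\cdot\rangle^{-20}*|h|^2.$$
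A unit ball centered at $x$ has $\gtrsim\langle x\rangle^3$ disjoint rotated copies. For radial $h$ it follows that
$$\Big(\sum_k|\square_kh(x)|^2\Big)^{1/2}\lesssim\langle x\rangle^{-7/8}\|\langle\cdot\rangle^{-5/8}h\|_2.$$
Take $h=e^{it\Delta}f_N$ and use (1.4). For $r>32$ this gives $\mathbb E\|\langle x\rangle^{3/4}F_N\|_{L^2L^r}\lesssim N^{-1/2-s}$. Bernstein's inequality remains valid with the weight $\langle x\rangle^{3/4}$, since the convolution kernels decay rapidly. Taking $r$ large proves (3.3). ∎

In case (a), fix $\sigma\in(15/19,s)$. In case (b) we may assume $s\le1/2$, and we fix $\sigma\in(\sqrt3/4,s)$. Fix $\omega$ as in Lemma 5.

For dyadic $n$, let $u^n$ solve (1.1) with data $P_{\le n}f^\omega$. By [10] and persistence of regularity, $u^n\in C^1(\mathbb R;H^\infty)$. Put $v^n=u^n-F_{\le n}$.

**Proposition 6.** $\ \sup_n\sup_{t\in\mathbb R}\|\nabla v^n(t)\|_2<\infty$.

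### Proposition 6 implies Theorem 1

We use the local theory and the conditional scattering theorem of Dodson–Lührmann–Mendelson.

**Theorem ([3]).** *Let $1/3<s<1$ and $f\in H^s$. There are space-time norms $X$ and $Y$, invariant under spatial translations and with $X$ controlling $L^4L^8$, for which the following hold.*

1. *Almost surely, $e^{it\Delta}f^\omega\in Y(\mathbb R)$.*
2. *For $\tilde F\in Y(\mathbb R)$, the problem $(i\partial_t+\Delta)v=\mathcal N(\tilde F+v)$, $v(0)=0$, has a maximal solution that lies locally in $C_t\dot H^1\cap X$.*
3. *If $\frac12\|\nabla v\|_2^2+\frac14\|v\|_4^4\le E$ on its lifespan, then $v$ is global, scatters in $\dot H^1$, and satisfies $\|v\|_{X(\mathbb R)}\le C(E,\|\tilde F\|_{Y(\mathbb R)})$.*

Discarding a null set, assume $F\in Y(\mathbb R)$. We apply the theorem with $\tilde F=F$ and with $\tilde F=F_{\le n}$. By (3.1), these functions are uniformly bounded in $L^2L^\infty\cap L^\infty L^2\subset L^3L^6$. On compact time intervals the corresponding solutions $v$ also lie in $L^3L^6$. So the nonlinearity is locally in $L^1L^2$, and $v\in C_tL^2$.

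For two solutions $u_i=\tilde F_i+v_i$ of this type, on an interval containing $t_0$, the Strichartz estimates give
$$\|u_1-u_2\|_{L^\infty L^2}\le\|(u_1-u_2)(t_0)\|_2+C\sum_{i=1}^2\big(\|v_i\|_{L^4L^8}^2+\|\tilde F_i\|_{L^2L^\infty}^2\big)\|u_1-u_2\|_{L^\infty L^2}.\tag{3.4}$$
Subdividing the interval gives uniqueness. In particular, $v^n$ agrees with the maximal solution with forcing $F_{\le n}$.

Translation invariance gives $\|F_{\le n}\|_Y\lesssim\|F\|_Y$. Proposition 6, Sobolev embedding and item 3 then give $\sup_n\|v^n\|_{L^4L^8}<\infty$.

Let $v$ be the maximal solution with forcing $F$, and let $u=F+v$. By (3.4) and subdivision, $v^n(t)\to v(t)$ in $L^2$ throughout the lifespan of $v$. Hence $v$ is bounded in $H^1$. By item 3, it is global, lies in $L^4L^8$, and scatters in $\dot H^1$. Finally,
$$|\mathcal N(u)|\lesssim(|v|^2+|F|^2)|u|\in L^2L^{4/3}+L^1L^2,$$
so $e^{-it\Delta}v(t)$ also converges in $L^2$. This proves Theorem 1. ∎

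### Setup for Proposition 6

We treat positive times; negative times are identical. Fix $n$ and write $u=u^n$, $v=v^n$ and $G=F_{\le n}=\sum_{N\le n}F_N$. The pieces $G_N=P_{\le n}F_N$ also obey (3.1), and (3.3) in the radial case.

As in [6], we absorb a total time derivative into the energy. Put
$$\mathcal E(t)=\tfrac12\|\nabla v(t)\|_2^2+\tfrac14\|u(t)\|_4^4,\qquad K^2=1+\sup_{[0,T]}\mathcal E.$$
After decreasing $T$, we may assume that the supremum is attained at $T$. From now on, space-time norms are over $I=[0,T]$, and constants are independent of $n$ and $T$. We must prove $K\lesssim1$.

Mass conservation and the definition of $K$ give
$$\|u\|_{L^\infty L^2}+\|v\|_{L^\infty L^2}\lesssim1,\qquad\|\nabla v\|_{L^\infty L^2}+\|u\|_{L^\infty L^4}^2+\|v\|_{L^\infty B}^2\lesssim K.\tag{3.5}$$
The last bound follows from $\|v_N\|_2\lesssim\min(1,K/N)$.

Since $iv_t=-\Delta v+\mathcal N(u)$ and $G_t=i\Delta G$, we have $\mathcal E'=\operatorname{Im}\int\Delta\bar G\,\mathcal N(u)$. Integrate by parts. The real term $2|u|^2|\nabla G|^2$ drops out, and $\mathcal E(0)\lesssim1$ by (3.1). Thus
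$$K^2\lesssim1+\Big|\iint|u|^2\nabla\bar G\cdot\nabla v\Big|+\Big|\iint\bar u^2\,\nabla G\cdot\nabla(v+G)\Big|.\tag{3.6}$$

## 4. The energy bound for general data

Here $\sigma>15/19>3/4$. By (3.1) and (3.5), $\|u\|_{L^\infty B}^2\lesssim K$. Theorem 2 with $e=0$, together with (1.3), gives
$$\mathcal Z(u)+\|u\|_{L^4_{t,x}}^4\lesssim K.\tag{4.1}$$
We also have
$$\|u_M\|_{L^\infty L^2}\lesssim\min(1,K/M)+M^{-\sigma}\lesssim(K/M)^{3/4}.\tag{4.2}$$

### Step 1: mass transfer at frequency $M$

We claim that
$$\|u_M\|_{L^\infty L^2}^2+\|u_M\,P_M\mathcal N(u)\|_{L^1_{t,x}}\lesssim K^{3/2}M^{-1/2}.\tag{4.3}$$
The first term is covered by (4.2). For $M=1$, the second is covered by (4.1).

For $M\ge2$, put $U=|u|+|u(\cdot-y)|+|u_M|$. Then $|D_yu|\le(U|D_yv|)^{1/2}+|D_yG|$, so
$$|u_M\,D_y\mathcal N(u)|\lesssim U^{7/2}|D_yv|^{1/2}+U^3|D_yG|.$$
We have $\|D_yv\|_{L^\infty L^2}\lesssim K|y|$, $\|D_yG\|_{L^2L^\infty}\lesssim|y|^{1/2}$ and $\|U^3\|_{L^2L^1}\lesssim K^{1/2}$. Hence (1.3) and (4.1) give
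$$\|u_M\,D_y\mathcal N(u)\|_{L^1_{t,x}}\lesssim K^{3/2}|y|^{1/2}.$$
The kernel of $P_M$ has mean zero, so integrating against it in $y$ proves (4.3).

### Step 2: a bilinear estimate

We claim that, for all $M$ and $N$,
$$\|u_M\nabla F_N\|_{L^2_{t,x}}\lesssim N^{1/2-\sigma}K^{3/4}M^{-1/4}.\tag{4.4}$$
Fix a small constant $c>0$, depending on $\varphi$. For $M>cN$, (4.4) follows from (4.2) and $\|\nabla F_N\|_{L^2L^\infty}\lesssim N^{1-\sigma}$.

For $M\le cN$ we use a directional interaction identity, in the spirit of Planchon–Vega [9] and of Bringmann's interaction flux estimate [1]. Let $g$ be a nonzero component of $\nabla e^{it\Delta}\square_kf_N$. Then $|k|\sim N$. Rotate coordinates so that $k=|k|e_1$, and write $x=(x_1,x')$. Define
$$a=\int|g|^2dx',\quad b=\int|u_M|^2dx',\quad j_a=\int j_1[g]\,dx',\quad j_b=\int j_1[u_M]\,dx'.$$
The local mass identities give
$$\frac d{dt}\iint_{x_1>y_1}a(x_1)b(y_1)\,dx_1dy_1=\int(j_ab-aj_b)\,dx_1+O\big(\|g\|_2^2\,\|u_MP_M\mathcal N(u)\|_1\big).$$

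For fixed $x',y'$, the function $\Phi(x_1)=g(x_1,x')\overline{u_M(x_1,y')}$ has Fourier support in $\xi_1\ge|k|/2$. By Plancherel,
$$\int(j_ab-aj_b)\,dx_1=\iiint2\operatorname{Im}(\bar\Phi\,\partial_1\Phi)\,dx_1dx'dy'\ge|k|\int ab\,dx_1.$$
The Fourier support of $g$ has bounded diameter, so Bernstein's inequality in $x'$ gives $|g|^2\lesssim a$. Integrating in time and using (4.3), we obtain
$$\|u_Mg\|_{L^2_{t,x}}^2\lesssim N^{-1}K^{3/2}M^{-1/2}\|g(0)\|_2^2.$$

Summing over $k$ gives $\|u_M\Sigma_N\|_{L^2_{t,x}}\lesssim N^{1/2-s}K^{3/4}M^{-1/4}$. Bernstein's inequality also gives $\|u_ME_N\|_{L^2_{t,x}}\lesssim MN^{-10}$. Now (3.2) yields (4.4).

### Step 3: closing the estimate

Since $1-\sigma<4/19$, we can choose $\theta\in(\frac13,\frac8{19})$ with $\theta/2>1-\sigma$. Put
$$q=\frac{10(1-\theta)}{2-\theta}\in[2,4],\qquad r=\frac{10}{3(1-\theta)}>5.$$
Write $u^2=\sum_Mu_M\tilde u_M$, where $\tilde u_M=u_{\le M}+u_{<M}$. By Hölder's inequality,
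$$\|u_M\tilde u_M\nabla F_N\|_{L^1L^2}\le\|u_M\nabla F_N\|_{L^2_{t,x}}^\theta\,\|\nabla F_N\|_{L^qL^\infty}^{1-\theta}\,\|u_M\|_{L^{5/2}L^5}^{1-\theta}\,\|\tilde u_M\|_{L^{5/2}L^r}.$$
By Bernstein and (4.1), the last factor is $\lesssim M^{(6\theta-2)/5}K^{2/5}$. Using (3.1), (4.1) and (4.4) for the other factors, we get
$$\|u_M\tilde u_M\nabla F_N\|_{L^1L^2}\lesssim N^{1-\sigma-\theta/2}\,M^{(19\theta-8)/20}\,K^{4/5+7\theta/20}.$$

The exponents of $M$ and $N$ are negative, and the exponent of $K$ is less than $18/19$. Summing this estimate, and also summing (4.4), gives
$$\|u^2\nabla G\|_{L^1L^2}\lesssim K^{18/19},\qquad\|u\nabla G\|_{L^2_{t,x}}\lesssim K^{3/4}.$$
Inserting these in (3.6) gives $K^2\lesssim1+K^{37/19}+K^{3/2}$. Hence $K\lesssim1$, which proves Proposition 6 in case (a). ∎

## 5. The energy bound for radial data

Put $\delta=\frac12-\sigma\in(0,\frac1{14})$. Lemma 5 gives
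$$\|F_N\|_{L^\infty L^2}\lesssim N^{\delta-1/2},\qquad\|F_N\|_{L^2L^\infty}\lesssim N^{\delta-1},\qquad\|\langle x\rangle^{3/4}\nabla F_N\|_{L^2L^\infty}\lesssim N^\delta,\tag{5.1}$$
the last for $N\ge2$. The norm $\|u\|_B$ is no longer controlled uniformly in $n$, so we need the forced form of Theorem 2.

**Lemma 7.** *We have $\|u\|_{L^4_{t,x}}^2\lesssim K^{1/2}$. Moreover, for every $M$,*
$$\big\|u^2-(u_{\le M})^2\big\|_{L^2_{t,x}}+\big\||u|^2-|u_{\le M}|^2\big\|_{L^2_{t,x}}\lesssim K^{3/4}M^{\delta-1/4}.\tag{5.2}$$

*Proof.* Let $\Lambda=1+\|u\|_{L^4_{t,x}}^2$. For $M\ge K$, put $w=v+G_{\le2M}$ and $e=\mathcal N(u)-\mathcal N(w)$. Then $(i\partial_t+\Delta)w=\mathcal N(w)+e$ and $w_{\le M}=u_{\le M}$.

By (5.1), $\|u-w\|_{L^2L^\infty}\lesssim M^{\delta-1}$ and $\|u-w\|_{L^4_{t,x}}\lesssim1$. Together with (3.5), this gives
$$\|e\|_{L^1L^2}\lesssim M^{\delta-1}\Lambda,\quad\|w\|_{L^\infty L^2}\lesssim1,\quad\|\nabla w\|_{L^\infty L^2}\lesssim M,\quad\|w\|_{L^\infty B}^2\lesssim K+M^{2\delta}.$$
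Set $A=K(1+K^{\delta-1}\Lambda)^{5/4}$. Theorem 2 gives
$$\mathcal Z(u_{\le M})\lesssim(1+M^{\delta-1}\Lambda)^{1/4}(K+M^{2\delta}+M^\delta\Lambda)\lesssim(M/K)^{2\delta}A.$$

Let $M_0\in[K,2K)$ be dyadic. By (1.3), $\|u_{\le M_0}\|_{L^4_{t,x}}^2\lesssim A^{1/2}$. For $M>M_0$, put $U_M=|u_{\le M}|+|u_{\le M/2}|$. Then $|u_M|\le|v_M|^{1/4}U_M^{3/4}+|G_M|$, so (1.3) and (5.1) give
$$\|u_MU_M\|_{L^2_{t,x}}\lesssim(K/M)^{1/4}\mathcal Z(U_M)^{1/2}+M^{\delta-1}\lesssim(K/M)^{1/4-\delta}A^{1/2}.\tag{5.3}$$

The function $|u_M|U_M$ bounds the dyadic increments of both $(u_{\le M})^2$ and $|u_{\le M}|^2$. Summing (5.3) therefore gives $\Lambda\lesssim A^{1/2}$. For $z=\Lambda/K^{1/2}$ this implies $z\lesssim(1+z)^{5/8}$. Thus $\Lambda\lesssim K^{1/2}$ and $A\lesssim K$.

For $M\ge M_0$, (5.2) follows by summing the tail of (5.3). For $M<M_0$ it follows from $\Lambda\lesssim K^{1/2}$. ∎

By (3.6),
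$$K^2\lesssim1+\sum_{N\le n}(|\mathcal A_N|+|\mathcal B_N|),$$
where
$$\mathcal A_N=\iint|u|^2\nabla\bar F_N\cdot\nabla v,\qquad\mathcal B_N=\iint\bar u^2\,\nabla F_N\cdot\nabla(v+F_{\le N}+F_{<N}).$$
Hölder's inequality, (5.1) and Lemma 7 give
$$|\mathcal A_N|+|\mathcal B_N|\lesssim N^\delta K^{3/2}+N^{2\delta}\lesssim N^{2\delta}K^{3/2}.\tag{5.4}$$
We will show that, for some $\varepsilon>0$ and all $N$ larger than a fixed constant,
$$|\mathcal A_N|+|\mathcal B_N|\lesssim N^{-\varepsilon}K^2.\tag{5.5}$$
This suffices. Using (5.4) for $N\le N_0$ and (5.5) for $N>N_0$ gives
$$K^2\lesssim N_0^{2\delta}K^{3/2}+N_0^{-\varepsilon}K^2,$$
and choosing $N_0$ to be a large constant gives $K\lesssim1$.

If $K\ge N^{1/2}$, then (5.5) follows from (5.4), since $2\delta<1/4$. So assume $K\le N^{1/2}$.

### Step 1: lowering the frequency of the coefficient

The condition $\sigma>\sqrt3/4$ is equivalent to $(1-4\delta)^2>8\delta$. We can therefore choose $\gamma$ with
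$$\frac{4\delta}{1-4\delta}<\gamma<\frac12-2\delta.$$
Put $\beta=\frac12-2\delta-\gamma>0$. Take a dyadic $M\sim N^\gamma$, and let $\ell=u_{\le M}$.

Replace $|u|^2$ by $|\ell|^2$ in $\mathcal A_N$, and $\bar u^2$ by $\bar\ell^2$ in $\mathcal B_N$. By (5.2) and the bound $\|u-\ell\|_{L^\infty L^2}\lesssim KM^{\delta-1/2}$, the error is
$$\lesssim N^\delta K^{7/4}M^{\delta-1/4}+N^{2\delta}KM^{\delta-1/2}.$$
This is acceptable for (5.5), because $\gamma(\frac14-\delta)>\delta$.

Let $V$ be either $|\ell|^2$ or $\bar\ell^2$. Its Fourier support lies in $|\xi|\le4M$. The equation and Bernstein's inequality give
$$\|\partial_t\ell\|_4\lesssim M^2(\|u\|_4+\|u\|_4^3)\lesssim M^2K\|u\|_4.$$
Consequently,
$$\|V\|_{L^2_{t,x}}\lesssim K^{1/2},\quad\|V\|_{L^\infty L^2}\lesssim K,\quad\|\widehat V\|_{L^\infty L^1}\lesssim M^2K,\quad\|\partial_tV\|_{L^2_{t,x}}\lesssim M^2K^{3/2}.\tag{5.6}$$

For large $N$ we have $16M\le N$. We may then insert $\tilde P_N=P_{\le4N}-P_{\le N/8}$ on the last factor of each integral. Put $b=\nabla\tilde P_N\mathcal N(u)$. By Lemma 7 and (5.1),
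$$\|D_y\mathcal N(u)\|_{L^2L^1}\lesssim\|u\|_{L^4_{t,x}}^2\|D_yv\|_{L^\infty L^2}+\|D_yG\|_{L^2L^\infty}\lesssim K^{3/2}|y|+|y|^{1-\delta}.$$
The kernel of $\nabla\tilde P_N$ has mean zero, so
$$\|b\|_{L^2L^1}\lesssim N^\delta K^{3/2}.\tag{5.7}$$

### Step 2: the term $\mathcal A_N$

Here $V=|\ell|^2$. Let $h=\nabla\tilde P_Nv$, so that $(i\partial_t+\Delta)h=b$. We must estimate $\iint V\nabla\bar F_N\cdot h$.

Put $\tau=N^{-2\delta-\beta}M^{-2}K^{-1}$, and divide $I$ into $\lceil T/\tau\rceil$ equal intervals $I_\nu=[t_\nu,t_{\nu+1}]$. Then
$$\sum_\nu\|V\|_{L^\infty(I_\nu;L^2)}^2\lesssim K/\tau.\tag{5.8}$$
If there is only one interval, this follows from $K^2\le K/\tau$. Otherwise the intervals have length comparable to $\tau$. The fundamental theorem of calculus then bounds the sum by a multiple of $\tau^{-1}\|V\|_{L^2_{t,x}}^2+\|V\|_{L^2_{t,x}}\|\partial_tV\|_{L^2_{t,x}}$, and (5.6) applies.

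On $I_\nu$, write
$$h(t)=e^{i(t-t_\nu)\Delta}h(t_\nu)-i\int_{t_\nu}^te^{i(t-t')\Delta}b(t')\,dt'.$$
By (1.4), (5.1) and (5.8), the free parts contribute at most a multiple of
$$N^{-1/2}K\sum_\nu\|V\|_{L^\infty(I_\nu;L^2)}\|\langle x\rangle^{3/4}\nabla F_N\|_{L^2(I_\nu;L^\infty)}\lesssim N^{\delta-1/2}K(K/\tau)^{1/2}\sim N^{-\beta/2}K^2.$$

For the Duhamel parts we use the Galilean identity, as in Journé–Soffer–Sogge [4]:
$$e^{it\Delta}(e^{ix\cdot\xi}g)(x)=e^{ix\cdot\xi-it|\xi|^2}(e^{it\Delta}g)(x-2t\xi).$$
Expand $V(t)$ as a Fourier integral. Since $F_N$ is a free solution, we obtain
$$\big\|e^{i(t'-t)\Delta}[V(t)\nabla F_N(t)]\big\|_\infty\lesssim\|\widehat V(t)\|_1\,\|\nabla F_N(t')\|_\infty.$$
By duality, (5.6) and (5.7), the Duhamel parts contribute at most a multiple of
$$\tau M^2K\,\|\nabla F_N\|_{L^2L^\infty}\|b\|_{L^2L^1}\lesssim N^{-\beta}K^{3/2}.$$
This proves (5.5) for $\mathcal A_N$.

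### Step 3: the term $\mathcal B_N$

This term is nonresonant, and we integrate by parts in time. Now put
$$V=\bar\ell^2,\qquad h=\nabla\tilde P_N(v+F_{\le N}+F_{<N}),\qquad g=\Delta^{-1}\nabla F_N.$$
Again $(i\partial_t+\Delta)h=b$. By (5.1) and $K\le N^{1/2}$,
$$\|h\|_{L^\infty L^2}\lesssim N^{1/2+\delta},\qquad\|g\|_{L^\infty L^2}\lesssim N^{\delta-3/2},\qquad N\|g\|_{L^2L^\infty}+\|\nabla g\|_{L^2L^\infty}\lesssim N^{\delta-1}.$$
The equations for $g$ and $h$ give
$$2i\int V\nabla F_N\cdot h=\frac d{dt}\int Vg\cdot h-\int\big[(\partial_tV+i\Delta V)g+2i(\nabla V\cdot\nabla)g\big]\cdot h+i\int Vg\cdot b.$$
Integrate over $I$ and use (5.6) and (5.7):
$$\Big|\iint V\nabla F_N\cdot h\Big|\lesssim M^2KN^{2\delta-1}+M^2K^{3/2}N^{2\delta-3/2}+MK^{3/2}N^{2\delta-1/2}+M^2K^{5/2}N^{2\delta-2}.$$
Since $M\sim N^{1/2-2\delta-\beta}$ and $K\le N^{1/2}$, each term is $O(N^{-\beta}K^{3/2})$.

This proves (5.5), and hence Proposition 6 in case (b). The proof of Theorem 1 is complete. ∎
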